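\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\CC{{\mathbb{C}}}\def\FF{{\mathbb{F}}}\def\PP{{\mathbb{P}}}
\def\QQ{{\mathbb{Q}}}\def\ZZ{{\mathbb{Z}}}
\def\cO{{\mathcal{O}}}\def\cA{{\mathcal{A}}}\def\cC{{\mathcal{C}}}
\def\cE{{\mathcal{E}}}\def\cX{{\mathcal{X}}}\def\cY{{\mathcal{Y}}}
\def\hA{{\widehat{\mathcal{A}}}}
\def\dR{{\mathrm{dR}}}\def\prim{{\mathrm{prim}}}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Reduction modulo two and irrationality of GM-fourfolds]{Reduction modulo two and irrationality of Gushel-Mukai fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a special Gushel-Mukai fourfold $y^2=f$ is irrational as soon as the reduction of $f$ in characteristic two satisfies an explicit Zariski open condition. The same holds for every Gushel-Mukai fourfold, ordinary or special, congruent to it modulo four. We deduce explicit equations, with integer coefficients, of irrational and Hodge general Gushel-Mukai fourfolds.
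\end{abstract}

\maketitle

\section{Introduction}

Using the atoms of \cite{kkpy}, Benedetti, Manivel and Perrin proved in \cite{bmp} that a Gushel-Mukai fourfold is irrational when it is Hodge general, that is, when all its Hodge classes come from the Grassmannian. They also showed that the primitive cohomology of a rational one is, over $\QQ$, that of a K3 surface. Fay deduced that the very general member of infinitely many Noether-Lefschetz divisors is irrational \cite{fay}. More recently, the method was refined in \cite{oai, jg} so as to keep track of the intersection form.

\smallskip
The hypotheses of these theorems bear on the Hodge structure, and they exclude countably many subvarieties of the moduli space. Specialization theorems such as those of \cite{mp} provide Hodge general varieties over number fields, but not their equations. We do not know of any explicit Gushel-Mukai fourfold over $\QQ$ that has been proved irrational; for threefolds, see \cite{dm}.

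\smallskip
In this paper we replace the countably many conditions by finitely many inequalities in characteristic two. Denote by $p_{ij}$, for $0\le i<j\le 4$, the Pl\"ucker coordinates of $G(2,5)$, and by $y$ the extra coordinate on the cone $CG\subset\PP^{10}$ over $G(2,5)$. The equations $p_{03}=p_{12}$ and $p_{04}=p_{13}$ cut out the quintic del Pezzo fourfold $W\subset G(2,5)$. In characteristic two, a general quadric $f$ has $22$ nondegenerate critical points on $W$. Let $\theta_1,\dots,\theta_{22}$ be the values at these points of $f$ divided by its Hessian. We call $f$ {\it admissible} if
\begin{equation}\label{adm}
\sum_{i\in I}\theta_i\ne 0\quad\text{for every nonempty $I$ with $|I|\equiv 0$ or $1 \bmod 4$.}
\end{equation}

\begin{theorem}\label{main}
Let $R$ be a subring of $\CC$, and let $X\subset CG$ be defined by
\begin{equation}\label{eqX}
p_{03}-p_{12}=4\ell_1,\qquad p_{04}-p_{13}=4\ell_2,\qquad y^2=f+4h.
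\end{equation}
Here $\ell_1,\ell_2$ are linear forms and $f,h$ are quadratic forms with coefficients in $R$, and $f$ does not involve $y$. Suppose that some morphism from $R$ to a field of characteristic two sends $f$ to an admissible quadric. Then $X$ is a smooth Gushel-Mukai fourfold, and it is irrational.

The admissible quadrics form a dense Zariski open set, which contains
$$f_0=p_{01}p_{02}+p_{02}p_{24}+p_{03}p_{23}+p_{04}p_{14}+p_{24}p_{34}.$$
\end{theorem}

Algebraically independent coefficients give back the irrationality of the very general ordinary or special fourfold. At the other extreme one can take $R=\ZZ$. In that case we prove more (Theorem \ref{general}):

\begin{quote}
\emph{The fourfold cut out in $G(2,5)$ by $p_{03}=p_{12}$ and $(p_{04}-p_{13})^2=16f_0$ is smooth, Hodge general and irrational. So is the double cover $y^2=f_0$ of $W$.}
\end{quote}

The reduction of $X$ is an inseparable double cover of $W$ with $22$ nodes. We attach to each node a vanishing cycle in $2$-adic de Rham cohomology. We show that algebraic classes have rational coordinates in the resulting basis, and that the periods of a generator of $H^{3,1}$ reduce to the square roots of the $\theta_i$. This gives the following statement (Proposition \ref{squares}), to which the quantum obstruction applies:

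\begin{quote}
\emph{Under the hypotheses of Theorem \ref{main}, the self-intersection of a nonzero primitive Hodge class is never a sum of two rational squares.}
\end{quote}

Several ideas come from elsewhere. Sums of two squares enter the rationality problem in \cite{fay}. Degenerations to inseparable covers were introduced by Koll\'ar \cite{ko}, who used differential forms on the special fiber rather than periods. The $21$ nodes of inseparable K3 double planes, and the associated binary codes, were studied by Shimada \cite{sh}. Picard groups of K3 surfaces were bounded through congruences modulo $p^2$ in \cite{ej}. Our local complex is a formal twisted de Rham complex as in \cite{ss}, with the prime $2$ in the role of the formal parameter.

\smallskip
The condition we obtain is sufficient, and it is open in characteristic two, not in the complex moduli space. We do not characterize the rational Gushel-Mukai fourfolds, and we prove nothing about stable rationality.

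\section{Gushel-Mukai fourfolds modulo two}

\subsection{Equations and cohomology}
In every characteristic, the nonzero skew-symmetric forms in the pencil defining $W$ have rank four. So $W$ is smooth over $\ZZ$, with $K_W=\cO_W(-3)$. We use the coordinates
$$z=p_{01},\qquad (a,b,c,d)=(p_{02},p_{03},p_{04},p_{14}),\qquad (A,B,C)=(p_{23},p_{24},p_{34}),$$
in which the equations of $W$ are
\begin{equation}\label{eqW}
\begin{gathered}
zA=ac-b^2,\qquad zB=ad-bc,\qquad zC=bd-c^2,\\
aC-bB+cA=0,\qquad bC-cB+dA=0.
\end{gathered}
\end{equation}
The chart $z=1$ is an affine space with coordinates $a,b,c,d$. On this chart the generator $\Omega_W$ of $K_W(3)$ is $da\wedge db\wedge dc\wedge dd$.

A smooth fourfold $X$ given by (\ref{eqX}) is a Gushel-Mukai fourfold. It is ordinary if $y$ appears in $\ell_1$ or $\ell_2$, and special otherwise. In both cases $h^{3,1}=1$, $h^{2,2}=22$, and the lattice $H^4(X,\ZZ)$ is $\langle 1\rangle^{22}\oplus\langle -1\rangle^2$. The {\it ambient} classes, those coming from $G(2,5)$, span a sublattice $\langle 2\rangle^2$ (see \cite{dim, debkuz}). By Witt cancellation, their orthogonal is the quadratic space
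\begin{equation}\label{primform}
H^4(X,\QQ)^\prim\simeq \langle 1\rangle^{20}\oplus\langle -1\rangle^2.
\end{equation}
It splits as $N_X\oplus T_X$, where $N_X$ is the space of primitive Hodge classes and $T_X$ is the transcendental part.

\subsection{Admissible quadrics}
Let $k$ be an algebraically closed field of characteristic two, and $f$ a section of $\cO_W(2)$ over $k$. The transition functions of $\cO_W(2)$ are squares, so $df$ is a well-defined section of $\Omega^1_W(2)$. Its zeros are the {\it critical points} of $f$.

Near a critical point, trivialize $\cO_W(1)$, choose coordinates $s_1,\dots,s_4$, and write $\Omega_W=J\,ds_1\wedge\dots\wedge ds_4$. The point is {\it nondegenerate} if the Hessian of $f$ does not vanish there. We then denote by $\theta$ the value at this point of
$$\frac{fJ^2}{\det(\partial^2f/\partial s_i\partial s_j)}.$$
This does not depend on the coordinates. It does not depend on the trivialization either, since $f$, $J^2$ and the Hessian have weights $2$, $6$ and $8$.

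By definition, $f$ is admissible if it has exactly $22$ critical points $x_1,\dots,x_{22}$, all nondegenerate, and if (\ref{adm}) holds. In particular $f(x_i)\ne 0$.

\begin{lemma}\label{open}
Admissibility is a Zariski open condition.
\end{lemma}

\begin{proof}
The zero scheme of $df$ is proper over the space of quadrics, and \'etale exactly at the nondegenerate critical points. So the quadrics with exactly $22$ critical points, all nondegenerate, form an open set, over which this scheme is a finite \'etale cover. The function $\theta$ is regular on this cover.
\end{proof}

\subsection{The nodes}
From now on $O$ is a complete discrete valuation ring with uniformizer $\varpi$, residue field $k$, and fraction field $F$ of characteristic zero. We let
$$Q(u)=u_1u_2+u_3u_4,\qquad du=du_1\wedge du_2\wedge du_3\wedge du_4.$$
Suppose that $\ell_1,\ell_2,f,h$ have coefficients in $O$, and that the reduction of $f$ is admissible. The two linear equations in (\ref{eqX}) define a subscheme $\cY$ of the cone minus its vertex. Modulo $4$ it is the total space of $\cO_W(1)$. By adjunction, $K_\cY(4)$ has a generator $\Omega_\cY$ which is congruent to $dy\wedge\Omega_W$ modulo $4$. Let $\cX\subset \cY$ be the zero locus of $\Phi=y^2-f-4h$.

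\begin{lemma}\label{node}
The scheme $\cX$ is a projective flat local complete intersection over $O$, with smooth generic fiber of dimension four. At the point above $x_i$, one can modify $y$ and choose formal coordinates $u_1,\dots,u_4$ so that
$$\Phi=y^2-m_i-Q(u),\qquad \Omega_\cY=G\,dy\wedge du,\qquad G\equiv J\bmod 2,$$
with $m_i\in O^\times$ and $J\in O[[u]]$. Moreover $m_iJ(0)^2$ reduces to $\theta_i$.
\end{lemma}

\begin{proof}
The special fiber is the double cover $y^2=f$ of $W_k$. It has the expected dimension, and it is smooth except at the points above the $x_i$, which we also denote by $x_i$. The quadric $\Phi=0$ misses the vertex. So $\cX$ is a projective flat local complete intersection.

Trivialize $\cO(1)$ by a Pl\"ucker coordinate. By Hensel's lemma, $x_i$ lifts to an $O$-point of $W$ where $df=0$. The quadratic part of $f$ at this point is nondegenerate, hence equivalent to $Q$ since $k$ is algebraically closed. The partial derivatives of $Q$ are the coordinates, so the higher order terms can be removed degree by degree. We get $f|_W=m_i+Q(u)$ and $\Omega_W=J\,du$. The Hessian of $Q$ is $1$, so $m_iJ(0)^2$ reduces to $\theta_i$.

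Now lift the functions $u_j$, which are defined modulo $4$ on $\cY$, to the completion of $\cY$ at $x_i$. Then $\Phi=y^2-m_i-Q(u)-4h_1$ for some formal function $h_1$, and $y$ is a unit. By Hensel's lemma we can solve $w^2+w=-h_1/y^2$. It remains to replace $y$ by $y(1+2w)$, whose square is $y^2-4h_1$. This does not change $y$ modulo $2$.

The completed local ring of $\cX$ at $x_i$ becomes regular once $2$ is inverted. Since $\cX$ is proper, its generic fiber is smooth.
\end{proof}

After a finite extension of $O$ we may write $m_i=\gamma_i^2$. Rescaling $y$ and $u$ by $\gamma_i$ then identifies the completed local ring of $\cX$ at $x_i$ with
$$\Lambda=O[[u]][y]/(y^2-1-Q(u)).$$
A closed point equipped with such an identification will be called a {\it standard node}.

\section{Vanishing cycles in de Rham cohomology}

In this section $\cX$ is any projective flat local complete intersection over $O$, whose generic fiber $X$ is a smooth fourfold. We denote by $(\,,\,)$ the intersection form on $H^4_\dR(X)$. Let $\cA^\bullet$ be the de Rham complex of $\cX/O$ modulo its $\varpi$-power torsion. Its hypercohomology groups are finite $O$-modules, which give the de Rham cohomology of $X$ when $2$ is inverted.

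\subsection*{The local complex}
Let $\hA^\bullet$ be the completion of $\cA^\bullet$ at a standard node, and $\Omega_0^\bullet$ the complex of continuous differential forms on $O[[u]]$. The involution $y\mapsto -y$ splits forms into even and odd parts:
$$\hA^j[1/2]=\Omega_0^j[1/2]\oplus y\,\Omega_0^j[1/2].$$
Since $d(y\eta)=y\,(d\eta+\frac{dQ}{2(1+Q)}\wedge\eta)$, the modules $\cC^j=2^{4-j}y\,\Omega_0^j$ form a subcomplex of $\hA^\bullet$. The module $\cC^4$ is generated by
$$\epsilon=\frac{du}{y^3}.$$

\begin{lemma}\label{koszul}
The inclusion $O\epsilon[-4]\to\cC^\bullet$ is a quasi-isomorphism. For $g\in O[[u]]$, the scalar $\lambda(g)\in O$ such that $g\epsilon-\lambda(g)\epsilon\in d\,\cC^3$ is congruent to $g(0)$ modulo $\varpi$. Moreover $\cC^\bullet/\varpi^n$ is exact outside the closed point, for every $n$.
\end{lemma}

\begin{proof}
Modulo $\varpi$ the differential is the wedge product with $dQ/(1+Q)$. So $\cC^\bullet/\varpi$ is the Koszul complex of a regular system of parameters of $k[[u]]$, and all the assertions hold modulo $\varpi$. They follow in general because the $\cC^j$ are flat over $O$ and $\varpi$-adically complete.
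\end{proof}

Define $\rho:\hA^4[1/2]\to F$ by sending a form with odd part $g\epsilon$ to $\lambda(g)$. This functional kills exact forms. It is bounded on $\hA^4$, which is a finite $O[[u]]$-module. Each standard node $x$ therefore defines a linear form
$$\rho_x:H^4_\dR(X)\longrightarrow F.$$
It is obtained by representing a class by a $4$-form on an affine neighborhood of $x$, and applying $\rho$ to its germ.

\subsection*{Classes supported at a node}

\begin{lemma}\label{support}
There is a constant $\kappa\in F$, independent of $\cX$, with the following property. For each standard node $x$ there is a class $\epsilon_x\in H^4_\dR(X)$ such that $\rho_x(\epsilon_x)=1$, such that $\rho_{x'}(\epsilon_x)=0$ at any other standard node $x'$, and such that
$$(\epsilon_x,\xi)=\kappa\rho_x(\xi)\qquad\text{for all }\xi\in H^4_\dR(X).$$
\end{lemma}

\begin{proof}
Write $H^\bullet_x$ for hypercohomology with support in $x$. It is not affected by completion at $x$. By Lemma \ref{koszul},
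$$H^4_x(\cC^\bullet/\varpi^n)=H^4(\cC^\bullet/\varpi^n)=(O/\varpi^n)\,\epsilon.$$
Consider the images of $\epsilon$ under the maps
$$H^4_x(\cC^\bullet/\varpi^n)\longrightarrow H^4_x(\cA^\bullet/\varpi^n)\longrightarrow H^4(\cX,\cA^\bullet/\varpi^n).$$
They are compatible when $n$ varies. Since $\cA^\bullet$ is flat over $O$ with finitely generated hypercohomology, they define a class $\epsilon_x\in H^4(\cX,\cA^\bullet)$. Modulo $d\hA^3+\varpi^n\hA^4$, its germ is $\epsilon$ at $x$ and zero at $x'$. This holds for all $n$ and $\rho$ is bounded, so $\rho_x(\epsilon_x)=1$ and $\rho_{x'}(\epsilon_x)=0$.

Let $\xi\in H^4(\cX,\cA^\bullet)$. Modulo $\varpi^n$, the product $\epsilon_x\cup\xi$ comes from a class in $H^8_x(\cA^\bullet/\varpi^n)$, which only depends on the germ $\xi_x\in H^4(\hA^\bullet)$. The group $H^8_x(\cA^\bullet/\varpi^n)$ is a quotient of $H^4_x(\cA^4/\varpi^n)$. Up to a universal sign, the de Rham trace is induced by the canonical map from $\cA^4$ to the relative dualizing sheaf, followed by the trace of Grothendieck duality. On classes supported at $x$ the latter is the Grothendieck residue, which only depends on $\Lambda$ (see \cite{ha}). Therefore
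$$(\epsilon_x,\xi)=\psi(\xi_x)$$
for a linear form $\psi$ on $H^4(\hA^\bullet)$ which is independent of $\cX$.

The involution of $\Lambda$ preserves the residue and changes the sign of $\epsilon$. So $\psi$ kills even forms. By Lemma \ref{koszul} we get $\psi=\kappa\rho$, with $\kappa=\psi(\epsilon)$.
\end{proof}

\subsection*{Computation of $\kappa$}
Since $\kappa$ is universal, we can compute it on the quadric $y^2=z^2+Q(u)$ in $\PP^5_O$. This has a standard node $x$ at $u=0$, $y=z$. The middle cohomology of the generic fiber has an orthonormal basis given by the planes
$$\Pi=\{u_1=u_3=0,\ y=z\},\qquad \Pi'=\{u_1=u_3=0,\ y=-z\}.$$
On the affine chart $U=\{z=1\}$ we have $[\Pi']=-[\Pi]$, and $H^4_\dR(U)=F[\Pi]$ is odd.

By the Gysin sequence, removing the fixed divisor $y=0$ does not change the odd part of the cohomology of $U$. The algebraic form $\epsilon$ thus has class $r[\Pi]$ for some $r$. Everything here is defined over $\QQ$, so $r\in\QQ$. Since $\rho(\epsilon)=1$, we get $r\ne 0$ and
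$$\rho_x([\Pi])=1/r,\qquad \rho_x([\Pi'])=-1/r.$$
By Lemma \ref{support}, $\epsilon_x=(\kappa/r)([\Pi]-[\Pi'])$. The equality $\rho_x(\epsilon_x)=1$ then gives $\kappa=r^2/2$.

\medskip
For an arbitrary $\cX$, we call $\delta_x=(2/r)\epsilon_x$ the {\it vanishing cycle} of the standard node $x$. Lemma \ref{support} now reads
\begin{equation}\label{delta}
(\delta_x,\xi)=r\rho_x(\xi),\qquad (\delta_x,\delta_x)=2,\qquad (\delta_x,\delta_{x'})=0\quad\text{for }x'\ne x.
\end{equation}

\subsection*{Products with algebraic classes}

\begin{prop}\label{integer}
For any vector bundle $\cE$ on $X$, the number $(\delta_x,\ch_2(\cE))$ is an integer. It is zero if $\cE$ extends to a vector bundle on $\cX$.
\end{prop}

\begin{proof}
If $\cE$ extends, it is trivial near $x$, and the second assertion follows from (\ref{delta}).

For the first one, the substitution $y=1+2w$, $u=2v$ identifies $U$ with the generic fiber of the {\it smooth} $O$-algebra
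$$S=O[w,v]/(w^2+w-Q(v)).$$
Let $S^\dagger$ be its weak completion \cite{mw}. This is a noetherian ring \cite{fu} whose Jacobson radical contains $\varpi$. It is regular, since $S^\dagger/\varpi=S/\varpi$ is regular. The spectrum of $S$ is the complement of a smooth relative divisor in a smooth projective $O$-scheme. So by the comparison theorem of \cite{bc}, the de Rham cohomology of $S^\dagger[1/2]$ is that of $U$.

The same substitution sends $O[[u]]$ to overconvergent series, and defines a morphism $\Lambda\to S^\dagger$. The induced map $\hA^4[1/2]\to H^4_\dR(U)=F[\Pi]$ kills exact forms. It kills even forms because $[\Pi]$ is odd, and it sends $\epsilon$ to $r[\Pi]$. By (\ref{delta}), the pull-back of any $\xi\in H^4_\dR(X)$ to $S^\dagger[1/2]$ is therefore $(\delta_x,\xi)[\Pi]$.

The Chern character, computed from the curvature of a connection, commutes with this pull-back. It remains to see that $\ch_2$ sends $K_0(S^\dagger[1/2])$ to $\ZZ[\Pi]$. The map $K_0(S^\dagger)\to K_0(S^\dagger[1/2])$ is surjective by regularity. The map $K_0(S^\dagger)\to K_0(S/\varpi)$ is injective by Nakayama's lemma.

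Now $S/\varpi$ is the ring of a smooth four-dimensional quadric over $k$, minus a smooth hyperplane section. By the localization sequence, its Chow group is generated by the fundamental class and the plane $w=v_1=v_3=0$. Their structure sheaves generate $K_0(S/\varpi)$, and both lift to $S$. So $K_0(S^\dagger[1/2])$ is generated by $1$ and $\cO_\Pi$, and $\ch_2(\cO_\Pi)=[\Pi]$.
\end{proof}

\section{Irrationality of the fourfolds with admissible reduction}

We return to the Gushel-Mukai fourfold $\cX$ of Lemma \ref{node}, and we suppose that $O$ contains the $\gamma_i$. We get $22$ vanishing cycles $\delta_1,\dots,\delta_{22}$.

The ambient part of $H^4_\dR(X)$ is spanned by the classes $\ch_2$ of $\cO(1)$ and of the tautological bundle. By Proposition \ref{integer} the $\delta_i$ are primitive. By (\ref{delta}) they form an orthogonal basis of $H^4_\dR(X)^\prim$.

\begin{prop}\label{periods}
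There is a class $\omega\in \mathrm{Fil}^3H^4_\dR(X)$ such that $\pi_i=\rho_{x_i}(\omega)$ belongs to $O$, and $\pi_i^2$ reduces to $\theta_i$, for all $i$.
\end{prop}

\begin{proof}
Let $\omega=-4\,\mathrm{Res}_X(\Omega_\cY/\Phi^2)$. As the residue of a form with a double pole, it belongs to the third step of the Hodge filtration (see \cite[\S 6.1]{vo}; this is a local computation along $X$).

In the coordinates of Lemma \ref{node}, $\Omega_\cY=(G/2y)\,d\Phi\wedge du$. So up to an exact form, the germ of $\omega$ is
$$-\frac{4}{2y}\,\frac{\partial}{\partial y}\Big(\frac{G}{2y}\Big)du=\Big(G-y\frac{\partial G}{\partial y}\Big)\frac{du}{y^3}.$$
The factor in parentheses is congruent to $J$ modulo $2$. The odd part of the germ is thus $g(u)\,du/y^3$, with $g\in O[[u]]$ congruent to $J$ modulo $2$. After rescaling by $\gamma_i$ it becomes $\gamma_i\,g(\gamma_iu)\,\epsilon$. By Lemma \ref{koszul}, $\pi_i\equiv\gamma_iJ(0)$ modulo $\varpi$.
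\end{proof}

The class $\omega$ is orthogonal to $\mathrm{Fil}^2$, which contains $\omega$ itself and all the algebraic classes. In particular $\omega$ is primitive, so that $\omega=\frac r2\sum\pi_i\delta_i$ and
\begin{equation}\label{isotropic}
\pi_1^2+\dots+\pi_{22}^2=0.
\end{equation}
By Proposition \ref{integer}, a primitive algebraic class $\xi$ is of the form
\begin{equation}\label{relation}
\xi=\sum_i n_i\delta_i,\qquad\text{with}\quad n_i\in\QQ\quad\text{and}\quad \sum_i n_i\pi_i=0.
\end{equation}

\begin{prop}\label{squares}
Let $X$ be as in Theorem \ref{main}. Then $X$ is a smooth fourfold, and for $0\ne\xi\in N_X$ the number $(\xi,\xi)$ is not a sum of two rational squares.
\end{prop}

\begin{proof}
We may suppose that $R$ is finitely generated. Let $\mathfrak p$ be the kernel of the given morphism, and let $E\subset\CC$ be any finitely generated field containing $R$. Some discrete valuation ring of $E$ dominates $R_{\mathfrak p}$. After completing and extending it, we obtain a ring $O$ as above, with $E\subset F$, over which $f$ has admissible reduction. By Lemma \ref{node}, $X$ is a smooth fourfold.

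Since $X$ is uniruled, $\xi$ is algebraic \cite{cm}. It is therefore a rational combination of classes $\ch_2(\cE)$, and we choose $E$ so that these bundles are defined over it. Then $\xi$ defines a class in the de Rham cohomology over $F$, with the same intersection numbers, and (\ref{relation}) applies. Multiplying $\xi$ by a rational number, we may suppose that the $n_i$ are coprime integers.

Let $I$ be the nonempty set of indices for which $n_i$ is odd. Reducing the relation in (\ref{relation}) modulo $\varpi$ and squaring it, we get $\sum_{i\in I}\theta_i=0$. By (\ref{isotropic}), the sum over the complement of $I$ also vanishes. Admissibility leaves two cases.
\begin{itemize}
\item If $|I|\equiv 3\bmod 4$, then $\sum n_i^2\equiv 3\bmod 4$.
\item If $|I|\equiv 2\bmod 4$, the complement of $I$ has cardinality divisible by $4$, so it is empty. Then $\sum n_i^2\equiv 22\equiv 6\bmod 8$.
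\end{itemize}
In both cases the odd part of $(\xi,\xi)=2\sum n_i^2$ is congruent to $3$ modulo $4$. Such an integer is not a sum of two rational squares.
\end{proof}

Quantum cohomology enters through the following blowup formula, see \cite[Theorem 3.3]{oai}. It is derived from Iritani's decomposition theorem in \cite[Sections 2 and 3]{jg}. For a surface or a fourfold $M$, we denote by $T_M$ the orthogonal of the Hodge classes in the middle rational cohomology. The twist $(-1)$ changes the sign of the intersection form.

\begin{theorem*}
For each smooth projective rationally connected fourfold $M$, the genus zero Gromov-Witten invariants define a unital subalgebra $G_M$ of $\mathrm{End}(T_M)$ with the following property. Let $M'$ be the blowup of $M$ along a smooth connected center $Z$. If $Z$ is a surface, the usual orthogonal decomposition $T_{M'}=T_M\oplus T_Z(-1)$ gives $G_{M'}=G_M\times\QQ\,\mathrm{id}_{T_Z}$. Otherwise $T_{M'}=T_M$ and $G_{M'}=G_M$.
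\end{theorem*}

\begin{lemma}\label{obstruction}
If a smooth Gushel-Mukai fourfold $X$ is rational, then $(\xi,\xi)$ is a sum of two rational squares for some $0\ne\xi\in N_X$.
\end{lemma}

\begin{proof}[Proof, following \cite{oai} and \cite{fay}]
Consider the following property of a rational fourfold $M$: the space $T_M$ is an orthogonal sum of nonzero blocks, each Hodge isometric to $T_Z(-1)$ for some surface $Z$, and $G_M$ is spanned by the projectors onto these blocks. It holds for $\PP^4$, and it is preserved by blowups. It is also preserved by blowdowns. Indeed, if $T_Z\ne 0$, the factor $\QQ\,\mathrm{id}_{T_Z}$ of $G_{M'}$ must be spanned by one of the projectors, and $T_M$ is the sum of the other blocks.

By weak factorization the property holds for $X$. Since $h^{3,1}(X)=1$, there is a single block. So $T_X\simeq T_Z(-1)$ for a surface $Z$ with $p_g=1$, which we may suppose minimal. Noether's formula gives $b_2(Z)=22-8q-K_Z^2\le 22$, and $b_2^+(Z)=3$. A unimodular lattice is diagonalizable over $\QQ$ with entries $\pm1$. Hence
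$$T_X\oplus N'\simeq\langle 1\rangle^{19}\oplus\langle -1\rangle^3$$
for some quadratic space $N'$. Comparing with (\ref{primform}), Witt cancellation gives
$$N_X\oplus\langle -1\rangle^2\simeq N'\oplus\langle 1\rangle\oplus\langle -1\rangle.$$
The left hand side thus contains a nonzero isotropic vector. Its component in $N_X$ is the required class.
\end{proof}

Proposition \ref{squares} and Lemma \ref{obstruction} prove the first part of Theorem \ref{main}.

\section{An admissible quadric}\label{sec_example}

By Lemma \ref{open}, the proof of Theorem \ref{main} will be complete once we know that
$$f_0=za+aB+bA+cd+BC$$
is admissible. In this section all the computations are in characteristic two.

\subsection*{The hyperplane $z=0$}
We check with (\ref{eqW}) that it contains no critical point.

On the chart $d=1$, the functions $z,c,B,C$ are coordinates on $W$. For $z=0$ we have $f_0=BC+c^4C+c$, whose derivative with respect to $c$ is $1$.

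If $z=d=0$, then $b=c=0$ and $aC=0$, which defines two planes. On the plane $C=0$ we have $f_0=aB$, and on the plane $a=0$ we have $f_0=BC$. So the only possible critical point is the one where all the coordinates except $A$ vanish. Near this point, on the chart $A=1$, the functions $a,b,B,C$ are coordinates and $f_0$ has linear part $b$. So this point is not critical.

\subsection*{Computation of the critical points}
On the chart $z=1$ we have, over $\ZZ$,
\begin{equation}\label{f0}
f_0=a(dC+1)+c(d-bC)+a^2d-b^3,\qquad C=bd-c^2.
\end{equation}
The partial derivatives with respect to $a,c,b,d$ give the equations
$$dC=1,\qquad bC=d,\qquad ad^2=b^2+c^3,\qquad a^2+ac^2+b^2c+c=0.$$
Write $d=t^2$, with $t\ne 0$. The first three equations are equivalent to
$$b=t^4,\qquad c=t^{-1}+t^3,\qquad a=t^{-7}+t^{-3}+t+t^4+t^5.$$
The last one becomes $t^{-14}P(t)=0$, where
$$P(t)=t^{22}+t^{17}+t^{13}+t^9+t^8+t^5+1.$$
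Since $P'=t^4(t+1)^{12}$ and $P(0)=P(1)=1$, there are $22$ distinct critical points.

\subsection*{Computation of $\theta$}
The Hessian matrix is alternating, with Pfaffian
$$d^2(b^2+1)+c^4=t^4+t^{-4}\ne 0.$$
So the critical points are nondegenerate. By (\ref{f0}) the critical value is $a^2d+b^3=(at+t^6)^2$. Therefore
$$\theta=\tau^2,\qquad \tau=\frac{t^{11}+t^8+t^4+1}{t^{10}+t^2}.$$
Write $[i,j,\dots]$ for $t^i+t^j+\cdots$. Repeated squaring modulo $P$ gives
$$t^{2^{11}}=[17,16,12,11,10,9,8,7,6,5,4,3],\qquad t^{2^{22}}=t.$$
The irreducible factors of $P$ thus have degree $1$, $2$, $11$ or $22$, and they are not all of degree $11$. Since $P$ has no root in $\FF_4$, it is irreducible. In the field $\FF_2[t]/(P)$ we find
$$\begin{array}{rcl}
\tau&=&[20,18,17,15,13,12,11,10,8,7,6,4,2],\\
\tau^{2^{11}}+\tau&=&[21,19,17,16,14,13,12,11,10,9,7,4,3,1].
\end{array}$$
In particular $\tau^{2^{11}}+\tau$ does not belong to $\FF_2$.

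\subsection*{Conclusion}
Index the critical points by $i\in\ZZ/22$, the point $x_i$ corresponding to $t^{2^i}$. Then $\theta_i=\theta^{2^i}$.

\begin{prop}\label{example}
If $I\subset\ZZ/22$ is nonempty and $\sum_{i\in I}\theta_i=0$, then $I$ consists of the even indices, of the odd indices, or of all of them. In particular $f_0$ is admissible.
\end{prop}

\begin{proof}
Let $\FF_2[T]$ act on $\FF_{2^{22}}$, with $T$ acting as the Frobenius. The annihilator of $\tau$ is generated by a divisor of
$$T^{22}+1=(T+1)^2\phi^2,\qquad \phi=1+T+\dots+T^{10}.$$
The polynomial $\phi$ is irreducible because $2$ has order $10$ modulo $11$. We have just seen that $(T+1)^2\phi=(T+1)(T^{11}+1)$ does not kill $\tau$. So every polynomial that kills $\tau$ is divisible by $\phi^2=1+T^2+\dots+T^{20}$.

This applies to $\sum_{i\in I}T^i$, which has degree at most $21$. It must be $\phi^2$, $T\phi^2$ or $(1+T)\phi^2$. Thus $|I|$ is $11$ or $22$, and (\ref{adm}) holds.
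\end{proof}

\medskip\noindent {\it Remark.} The non admissible quadrics are contained in a hypersurface defined over $\FF_2$. Let $R$ be the ring of integers of a number field with a residue field $\FF_q$ of characteristic two. By Theorem \ref{main}, all the residue classes of quadrics $f$, except for a proportion $O(1/q)$, give only irrational fourfolds $y^2=f$.

\section{On Hodge general Gushel-Mukai fourfolds}

Theorem \ref{main} allows arbitrary ramification, and its proof does not exclude primitive Hodge classes. Over $\ZZ$ one can exclude them by looking at the equations modulo $4$.

\begin{theorem}\label{general}
Let $X$ be defined by (\ref{eqX}), where $f=f_0$ and $\ell_1,\ell_2,h$ have arbitrary integer coefficients. Then $X$ is Hodge general.
\end{theorem}

The two fourfolds of the introduction correspond to $\ell_1=h=0$, with $\ell_2=y$ and $\ell_2=0$ respectively.

\begin{proof}
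Suppose that $0\ne\xi\in N_X$. As in the proof of Proposition \ref{squares}, we get a ring $O$ and a nontrivial relation $\sum n_i\pi_i=0$ with rational coefficients.

Let $O_0\subset O$ be the ring of Witt vectors of $k$, and $F_0$ its fraction field. Since $X$ is defined over $\ZZ$, we can apply Lemma \ref{node} over $O_0$, trivializing $\cO(1)$ by $z$. The proof of Lemma \ref{koszul} works unchanged for the equation $y^2=m_i+Q(u)$ over $O_0$. So the form $g(u)\,du/y^3$ in the proof of Proposition \ref{periods} is cohomologous to an $O_0$-multiple of $du/y^3$. After rescaling, we find that
$$\pi_i\in\gamma_iO_0.$$

A unit of $O_0$ is the product of a square and of some $1+2e$. Its class modulo squares determines $e$ modulo $2$, and is determined by it. Let $e_i\in k$ be the invariant attached in this way to $m_i=\gamma_i^2$. By Kummer theory, square roots of elements in distinct square classes are linearly independent over $F_0$. So our relation splits according to the value of $e_i$.

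Take one nontrivial piece, make its coefficients coprime integers, and reduce it modulo $\varpi$. We get a nonempty set $I$ on which $e_i$ is constant, with $\sum_{i\in I}\theta_i=0$. By Proposition \ref{example}, we have $e_{i+2}=e_i$ for some $i$.

\smallskip
Let us compute the $e_i$. Since $f_0|_W=m_i+Q(u)$, the class of $m_i$ modulo $4$ is the value of $f_0$ at any $O_0$-point of $W$ lifting $x_i$. Lift $t$ and $a$ arbitrarily, and let
$$\nu=\frac{t^4}{1+t^4},\qquad c=t^{-1}+t^3,\qquad d=t^2(1+2\nu),\qquad b=-d^2.$$
Then $dC+1=1-d^4-dc^2$ is divisible by $4$, and so is $d-bC=d(dC+1)$. By (\ref{f0}),
$$m_i\equiv a^2t^2(1+2\nu)+t^{12}\equiv (at+t^6)^2+2(\nu a^2t^2+at^7)\mod 4.$$
Hence $e_i=e^{2^i}$, where
$$e=\frac{\nu a^2t^2+at^7}{(at+t^6)^2}=\frac{[27,26,23,20,4]}{(t^4+1)(t^{11}+t^8+t^4+1)^2}\in\FF_2[t]/(P).$$
The equality $e_{i+2}=e_i$ would mean that $e\in\FF_4$.

Modulo $P$, the numerator and the denominator of the last fraction are
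$$\alpha=[21,20,13,12,9,8,6,1,0],\qquad \beta=[21,20,16,5].$$
So $e\ne 0,1$. Moreover the remainder of $\alpha^2+\alpha\beta+\beta^2$ modulo $P$ has degree $21$, so $e^2+e+1\ne 0$. Thus $e\notin\FF_4$, a contradiction.
\end{proof}

\medskip\noindent {\it Remark.} The irrationality of the fourfolds of Theorem \ref{general} therefore also follows from the theorem of \cite{bmp} on Hodge general fourfolds, without Lemma \ref{obstruction}.

\end{document}
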